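\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
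\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\IC}{IC}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Saturation and poles of intertwining operators]{Saturation on conormal varieties and poles of intertwining operators for $p$-adic general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of the pole of the standard intertwining operator for every pair of irreducible representations of $p$-adic general linear groups. As conjectured by Droschl, it is the dimension of the space of homomorphisms between two generic commuting pairs, the objects that define the Pyasetskii involution. Neither pair is assumed to be rigid. The main step is a saturation theorem for generic homomorphisms over preprojective algebras of type $A$. We deduce the necessary condition for irreducibility of parabolic induction conjectured by Geiss--Schr\"oer and Lapid--M\'inguez.
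\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field and fix a supercuspidal representation $\rho$ of a general linear group over $F$. The irreducible representations with cuspidal support in $\{\rho\lvert\cdot\rvert^v\}_{v\in\Z}$ are the Zelevinsky representations $\pi_\m$, indexed by multi-segments $\m$ (\cite{Zel80}). Questions about parabolic induction reduce to this case by separating cuspidal lines.

A multi-segment is also the Jordan type of an operator $x$ of degree $-1$ on a graded vector space, that is, an orbit in a Vogan variety. The conormal variety consists of the commuting pairs $(x,y)$ with $y$ of degree $1$. Its irreducible components $Z_\m$ are the closures of the conormal bundles of the orbits. The Jordan type of $y$ at a generic point of $Z_\m$ is the Pyasetskii involution of $\m$. M{\oe}glin and Waldspurger computed it and identified it with the Zelevinsky involution (\cite{MW86}). Hazeltine and Lo extended the computation to classical groups (\cite{HL26}).

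A generic commuting pair is expected to control parabolic induction as well. Regard it as a graded $\BC[x,y]$-module, or equivalently as a module over a preprojective algebra of type $A$. Write $\hom(Z,Z')$ and $\ext^1(Z,Z')$ for the generic dimensions of $\Hom$ and $\Ext^1$ on $Z\times Z'$. These are computed from the ranks of explicit matrices of linear forms (\cite[\S2]{LM21}). Geiss--Schr\"oer (\cite{GS05}) and Lapid--M\'inguez (\cite{LM20,LM21}) conjectured that they govern irreducibility and socles. Droschl conjectured that they give the poles of intertwining operators, and verified this for a class of representations (\cite{Dro25}).

Recent work concerns \emph{rigid} components, those with an open orbit. Lapid and M\'inguez treated rigid multiplicity-free multi-segments (\cite{LM26}). Droschl used vanishing cycles to study socles and poles, and proved that $\pi_\m\times\pi_\m$ is irreducible when $Z_\m$ is rigid (\cite{Dro26}). Our main result is the formula for the poles with no hypothesis on either factor.

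\begin{thm}\label{thm main}
For all multi-segments $\m,\n$, the standard intertwining operator
\[ J(s):\pi_\m\lvert\cdot\rvert^s\times\pi_\n\longrightarrow\pi_\n\times\pi_\m\lvert\cdot\rvert^s \]
has a pole of order exactly $\hom(Z_\n,Z_\m)$ at $s=0$. Its leading Laurent coefficient has semisimple image, and is invertible if and only if $\ext^1(Z_\m,Z_\n)=0$.
\end{thm}

\begin{cor}\label{cor main}
Let $\m,\n$ be any multi-segments.
\begin{enumerate}
\item[(a)] If $\pi_\m\times\pi_\n$ is irreducible, then $\ext^1(Z_\m,Z_\n)=0$.
\item[(b)] If $\ext^1(Z_\m,Z_\n)=0$, then $\pi_\m\times\pi_\n$ is semisimple.
\item[(c)] Suppose that a generic extension $0\to N\to E\to M\to0$, with $N\in Z_\m$ and $M\in Z_\n$ generic, has multi-segment $\m+\n$. Then $\pi_{\m+\n}\hookrightarrow\pi_\m\times\pi_\n$.
\end{enumerate}
\end{cor}

Part (a) is the type $A$ case of the necessary condition in \cite[Conjecture 5.3]{GS05}. Part (c) is the case of \cite[Conjecture 5.1]{LM21} that goes back to \cite{LM20}. Our modules are the linear duals of those in \cite{LM21}. We do not prove that conjecture for generic extensions with other multi-segments.

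The heart of the paper is the following statement. Put $nZ_\m:=Z_{n\m}$.

\begin{thm}[Saturation]\label{thm sat}
For all components $Z,Z'$ and all $n,n'\geq1$,
\[ \hom(nZ,n'Z')=nn'\hom(Z,Z'),\qquad \ext^1(nZ,n'Z')=nn'\ext^1(Z,Z'). \]
\end{thm}

For quivers without relations, the analogous statement is due to Schofield (\cite{Sch92}). Derksen and Weyman deduced from it the Knutson--Tao saturation theorem (\cite{KT99,DW00}). Such a statement is not formal. Passing from $Z$ to $nZ$ replaces the variables of a matrix of linear forms by $n\times n$ matrices, and this can raise the rank by a factor larger than $n$. The generic skew-symmetric $3\times3$ matrix is an example.

The proof runs as follows. Jacquet modules detect the limit of $\frac1n\hom(nZ,Z')$ and show that it is a lower bound for the order of the pole. Vanishing cycles give the upper bound $\hom(Z,Z')$. Theorem \ref{thm sat} closes the gap. To prove it, we present modules by sequences of lattices over $\BC[[t]]$. Then $\hom$ becomes the valuation of a determinant of tensor products, and generic modules become monomial valuations on a unipotent group. On the side of $Z$, we show that these determinants span a complete linear system. On the side of $Z'$, a Frobenius splitting shows that this system has no base point at a monomial valuation.

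Several ideas are borrowed. The lattice model is that of \cite{JKS16}, and its monomial parametrization is modelled on \cite{Kam10}. Proposition \ref{prop Mukai} adapts Mukai's Chern class argument for moduli of sheaves (\cite{Muk87}). Corollary \ref{cor indep} is an analogue of the valuative independence of theta functions (\cite{CMMM25}). Proposition \ref{prop asym} follows the dimension count of \cite{CB96}. Vanishing cycles were applied to this problem in \cite{Dro26}.

The paper is organized as follows. We fix notation in \S\ref{sec conormal}. In \S\ref{sec flags} we study the Newton polytopes of the dual semicanonical basis, and in \S\ref{sec scaling} two ways of rescaling them. The lattice model is set up in \S\ref{sec lattices}. Theorem \ref{thm sat} is proved in \S\ref{sec sat}, and Theorem \ref{thm main} and Corollary \ref{cor main} in \S\ref{sec poles}.

\section{The conormal variety}\label{sec conormal}

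Fix $\ell\geq2$; it will vary in the course of the proofs. A \emph{module} is a finite-dimensional $\BC[x,y]$-module $M=\bigoplus_{v=1}^{\ell-1}M_v$, with $\deg x=-1$ and $\deg y=1$. Let $S_v$ be the simple module in degree $v$ and $\alpha_v$ its dimension vector. Let $(\cdot,\cdot)$ be the Cartan form of type $A_{\ell-1}$.

The module structures on a graded space of dimension $d$ form the conormal variety $\Lambda_d$, on which $H=\prod_v\GL(M_v)$ acts. Every component has dimension $\dim H-(d,d)/2$ (\cite{Lus91}). By \cite[Lemma 1]{CB00}, modules of dimensions $d$ and $d'$ satisfy
\begin{equation}\label{eq CB}
\ext^1(N,M)=\hom(N,M)+\hom(M,N)-(d,d').
\end{equation}
Lower case letters denote dimensions. A component in place of a module means the generic value.

Let $\bi=(i_1,\dots,i_m)$ be a word in $1,\dots,\ell-1$. A \emph{flag of type} $\ba$ in $M$ is a sequence of submodules $0=X_0\subseteq\dots\subseteq X_m=M$ with $X_k/X_{k-1}\cong S_{i_k}^{a_k}$. Let $P_\bi(M)$ be the convex hull of the types of the flags in $M$; it may be empty. Having a flag of a given type is a closed condition. So on a component $Z$ this polytope has a generic value $P_\bi(Z)$, which is contained in all its other values.

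If $M$ has a flag, it has a largest one $FM$, obtained by taking the whole $S_{i_k}$-part of the socle at each step. Homomorphisms preserve it, and its type is lexicographically largest. Consider the word
\[ \bj=(\ell-1;\ \ell-2,\ell-1;\ \dots;\ 1,2,\dots,\ell-1). \]
After the letter $v$ of the group that starts with $b$, the degree $v$ part of $FM$ is $\ker(x^{v-b+1}|M_v)$. Thus every module has a $\bj$-flag, and the type of $FM$ is an additive and injective function of the multi-segment of $x$. We denote it by $\ff(Z)$, where $Z$ is the component with that multi-segment.

Let $\sN=\sN_\ell$ be the group of upper unitriangular $\ell\times\ell$ matrices, and let $\se_v(z)=1+zE_{v,v+1}$. For each module $M$ there is a function $\delta_M\in\Z[\sN]$ such that, for every word,
\begin{equation}\label{eq delta}
\delta_M\bigl(\se_{i_1}(z_1)\cdots\se_{i_m}(z_m)\bigr)=\sum_\ba\chi(\text{flags of type $\ba$ in }M)\,z^\ba .
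\end{equation}
We have $\delta_{M\oplus M'}=\delta_M\delta_{M'}$. The generic values $\rho_Z$ of $\delta_M$ on the components form a basis of $\BC[\sN]$ (\cite{Lus00}, \cite[\S6]{GLS11}). The \emph{$\bi$-Newton polytope} of a function on $\sN$ is that of its pullback to the coordinates $z_k$.

\section{Flags and Newton polytopes}\label{sec flags}

Fix a word $\bi$. An integral linear form $\theta$ on $\Z^m$ is \emph{generic} if it vanishes on no nonzero integer vector in a box that is large compared with the modules under consideration.

Sums and intersections of flags are flags, and the types of $X+X'$ and $X\cap X'$ add up to those of $X$ and $X'$. So there is exactly one flag $X_\theta(M)$ on which a generic $\theta$ is maximal. We call its type the \emph{$\theta$-vertex} of $M$. Consequently $P_\bi(M)$ is the Newton polytope of $\delta_M$, and each vertex has coefficient $1$.

\subsection{Chains}
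We enlarge the class of flags to an abelian category.

\begin{defn}
A \emph{chain} is a bigraded $\BC[\bar x,\bar y,\zeta]$-module $X=\bigoplus X_{k,v}$ with finite-dimensional pieces, where $\bar x,\bar y,\zeta$ have degrees $(-1,-1)$, $(-1,1)$, $(1,0)$. We require that $X_{k,v}=0$ if $k\leq0$ or $v\notin[1,\ell-1]$, and that $\zeta:X_{k-1,v}\to X_{k,v}$ be bijective unless $1\le k\le m$ and $v=i_k$. Its \emph{type} is $(\dim X_k-\dim X_{k-1})_{1\le k\le m}$.
\end{defn}

Each $X_k$ is a module, with $x=\zeta\bar x$ and $y=\zeta\bar y$. Flags are the chains on which $\zeta$ is injective. A chain is determined by the spaces $X_{k,i_k}$ and the maps between them. Among these maps, $\bar x$ and $\bar y$ lower the index $k$, while $\zeta$ raises it and commutes with them. So chains are the modules over a finite-dimensional algebra.

Let $X$ be a flag of type $\ba$ in $M$ and $X'$ a chain of type $\bb$. Write $\Hom^{p,q}$ for the $\BC[\zeta]$-linear maps $X\to X'$ of degree $(p,q)$. Consider the complex $\sC^\bullet(X,X')$:
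\[ \Hom^{0,0}\xrightarrow{d^0}\Hom^{-1,-1}\oplus\Hom^{-1,1}\xrightarrow{d^1}\Hom^{-1,0}, \]
where $d^0\phi=([\bar x,\phi],[\bar y,\phi])$ and $d^1(f,g)=[x,g]-[y,f]$. Denote its cohomology by $H^i(X,X')$, of dimension $h^i(X,X')$. Then $H^0$ is the space of morphisms of chains. The $\BC[\zeta]$-module $X$ is free, with $a_k$ generators in degree $(k,i_k)$. So the complex is exact as a functor of $X'$, and its Euler characteristic is
\[ \langle\ba,\bb\rangle:=\sum_ka_kb_k+\sum_{k>l}(\alpha_{i_k},\alpha_{i_l})a_kb_l . \]
Note that $\langle\ba,\bb\rangle+\langle\bb,\ba\rangle=(\dim X_m,\dim X'_m)$.

\begin{lemma}\label{lem H2}
If $H^2(X,X')\neq0$, then there is a flag $\widetilde X\supsetneq X$ in $M$ such that $\widetilde X/X$ is a quotient of $X'$. In particular $H^2(FM,X')=0$ for every $X'$.
\end{lemma}
\begin{proof}
Put $Q=M[\zeta^{\pm1}]/X$, so that $Q_k=M/X_k$. A $\BC[\zeta]$-linear map $X\to Q$ of degree $(-1,0)$ lifts to an endomorphism of $M$. The lift is unique up to a map sending each $X_k$ into $X_{k-1}$, so it has a well-defined trace. By freeness of $X$, composition and trace identify the dual of $\Hom^{-1,q}$ with the $\BC[\zeta]$-linear maps $X'\to Q$ of degree $(0,-q)$. Up to signs, the transpose of $d^1$ is $\psi\mapsto([x,\psi],[y,\psi])$.

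So $H^2(X,X')^*$ consists of the maps $\psi:X'\to Q$ of degree $(0,0)$ that commute with $x,y,\zeta$. Such a map also commutes with $\bar x$ and $\bar y$, since in each degree $\zeta$ is bijective either into the source or out of the target. Its image is a chain of the form $\widetilde X/X$, with $\widetilde X$ a flag.
\end{proof}

Let $\Lambda_\ba$ be the scheme of module structures that preserve a fixed flag of type $\ba$ in a graded space. It is the zero fibre of the commutator map $\sC^1\to\sC^2$, whose differential is $d^1$. If $H^2(X,X)=0$, then $\Lambda_\ba$ is smooth at $X$, with tangent space $\ker d^1$.

\begin{lemma}\label{lem vertex}
Let $\theta$ be generic and $X=X_\theta(M)$.
\begin{enumerate}
\item[(a)] Suppose that every nonzero quotient $Y$ of a chain $X'$ with $Y_m=0$ has $\theta(Y)>0$. Then $H^2(X,X')=0$. This applies to $X'=X$.
\item[(b)] The module $M$ lies on a component with the same $\theta$-vertex as $M$.
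\end{enumerate}
\end{lemma}
\begin{proof}
A flag $\widetilde X\supsetneq X$ has $\theta(\widetilde X/X)<0$, so Lemma \ref{lem H2} gives the first assertion of (a). The kernel of a quotient $X\to Y$ with $Y_m=0$ is a flag in $M$, which gives the second.

For (b), let $\ba$ be the type of $X$, and let $H_X\subseteq H$ be the stabilizer of the flag. By (a), the variety $H\times^{H_X}\Lambda_\ba$ has dimension $\dim H-\langle\ba,\ba\rangle=\dim\Lambda_d$ at $X$. It maps properly to $\Lambda_d$, and the fibre over $M$ is one point. So its component through $X$ maps onto a component $Z\ni M$. Then $\ba\in P_\bi(Z)\subseteq P_\bi(M)$.
\end{proof}

\subsection{Vertices separate components}

\begin{prop}\label{prop Mukai}
For generic $\theta$, distinct components with non-empty polytopes have distinct $\theta$-vertices.
\end{prop}
\begin{proof}
Suppose that $Z\neq Z'$ both have $\theta$-vertex $\ba$. They have the same dimension vector $d$. Fix a graded space $E$ of dimension $d$. Consider pairs $(X',j')$, where $X'$ is a chain of type $\ba$ and $j':X'_m\to E$ is a graded linear map. Call such a pair \emph{stable} if
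\begin{enumerate}
\item[(i)] every nonzero subchain $Y$ with $j'(Y_m)=0$ has $Y_m=0$ and $\theta(Y)<0$, and
\item[(ii)] every nonzero quotient $Y$ with $Y_m=0$ has $\theta(Y)>0$.
\end{enumerate}
Encode $j'$ by arrows to a new vertex of dimension one. Then (i) and (ii) express King's stability for the weight $Y\mapsto\theta(Y)+c\dim Y_m$ with $c\gg0$, and semistability implies stability. The algebra is still finite-dimensional. By \cite{Kin94}, stable pairs have a projective moduli space $\mathfrak M$ with a universal family.

Let $M$ be generic in $Z$ or in $Z'$, let $X=X_\theta(M)$, and let $j:M\to E$ be a graded linear isomorphism. Then $(X,j)$ is stable. On $\mathfrak M$ we have the complex of vector bundles
\[ \sC^0(X,X')\xrightarrow{\ \phi\mapsto(d^0\phi,\ j'\phi_m)\ }\sC^1(X,X')\oplus\Hom_{\rm gr}(M,E)\xrightarrow{\ d^1\ }\sC^2(X,X'). \]
The second map is surjective on fibres, by Lemma \ref{lem vertex}(a). The first is injective on fibres: the image $Y$ of a nonzero element of its kernel would have $\theta(Y)<0$ by (i) for $X'$, and $\theta(Y)>0$ by (ii) for $X$. So the middle cohomology is a vector bundle $\mathcal E_X$, of rank $\dim H-(d,d)/2$. Its class in $K$-theory depends only on $\ba$.

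The element $(0,j)$ is a section of $\mathcal E_X$. It vanishes at $(X',j')$ exactly when there is a morphism $\phi:X\to X'$ with $j'\phi_m=j$. Such a $\phi$ is injective, hence an isomorphism. So the section has the single zero $(X,j)$.

Let $\mathfrak C\subseteq\mathfrak M$ be the closure of the set of points $(X_\theta(M),j)$ with $M$ generic in $Z$. It is irreducible of dimension $\dim Z$, which is the rank of $\mathcal E_X$. All its points have $X'_m\in Z$. Taking $M\in Z$, we see that the top Chern class of $\mathcal E_X$ has positive degree on $\mathfrak C$ (\cite[Proposition 14.1]{Ful98}). Taking $M\in Z'\setminus Z$, we get a bundle with the same Chern classes and a section with no zero on $\mathfrak C$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor indep}
Over any field, the $\rho_Z$ form a basis of the functions on $\sN$. For every word $\bi$, the $\bi$-Newton polytope of $\sum c_Z\rho_Z$ is the convex hull of the $P_\bi(Z)$ with $c_Z\neq0$. The same holds for the products $\rho_{Z_1}\otimes\dots\otimes\rho_{Z_n}$ on $\sN^n$.
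\end{cor}
\begin{proof}
For a generic linear form, the leading monomials of these functions are distinct and have coefficient $1$. So they cannot cancel. With the word $\bj$ this gives linear independence, and the number of components in each weight is the dimension of the weight space.
\end{proof}

\subsection{Asymptotic homomorphisms}
We now use the word $\bj\bj$, and extend $\ff(Z)$ by zero on its second half. For a component $Z$ and any module $M$, put
\[ h_\infty(Z,M):=\max\{\langle\ff(Z),\bc\rangle\mid\bc\in P_{\bj\bj}(M)\}. \]

\begin{prop}\label{prop asym}
We have $0\leq\hom(nZ,M)-n\,h_\infty(Z,M)\leq c_M$ for all $n$, where $c_M$ depends only on $M$.
\end{prop}
\begin{proof}
Put $\ba=n\ff(Z)=\ff(nZ)$. For $N$ generic in $nZ$ and a flag $X'$ of type $\bc$ in $M$, Lemma \ref{lem H2} gives $\hom(N,M)\geq h^0(FN,X')\geq\langle\ba,\bc\rangle$. This is the first inequality.

For the second, use the word $\bj$. Let $\mathcal Z\subseteq\Lambda_\ba$ be the open set on which the given flag $X$ is the largest one. It is smooth and equidimensional, and it represents all modules with the multi-segment of $nZ$. For $X\in\mathcal Z$, the functor $H^1(X,-)$ is right exact. Call a linear form $\eta$ on $H^1(X,Y)$ \emph{faithful} if it is nonzero on the image of $H^1(X,Y')$ for every nonzero subchain $Y'\subseteq Y$.

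Fix a chain $Y$. The kernels of $d^1$ on $\sC^1(X,Y)$ form a vector bundle on $\mathcal Z$. Inside its dual, the pairs $(X,\eta)$ with $\eta\in H^1(X,Y)^*$ are cut out by $\eta\circ d^0=0$. We claim that these equations are transversal at every faithful $\eta$. Suppose that $\phi\in\sC^0(X,Y)$ annihilates the image of their differential. Varying $\eta$ shows that $\phi$ is a morphism. Varying $X$ shows that $\eta$ vanishes on the image of $H^1(X,X)$ under $\phi$, which is the image of $H^1(X,\phi(X))$. So $\phi=0$, and the claim holds. Hence the faithful pairs, if there are any, have dimension $\dim\mathcal Z-\langle\ba,Y\rangle$.

Every form on $H^1(X,FM)$ comes from a faithful form on $H^1(X,FM/X')$, where $X'$ is the largest subchain on which it vanishes. The subchains of $FM$ form a variety; let $c_M$ be its dimension. Counting the pairs $(X,\eta)$, we find an $X'$ with
\[ \min_Xh^1(X,FM)\leq c_M-\langle\ba,FM/X'\rangle. \]
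Since $H^0(FN,FM)=\Hom(N,M)$, this says that $\hom(nZ,M)\leq c_M+\langle\ba,X'\rangle$. Finally, $X'$ extends to a $\bj\bj$-flag in $M$, and the second half does not contribute to $\langle\ba,\cdot\rangle$.
\end{proof}

Apply Lemma \ref{lem vertex}(b) to a generic perturbation of $\langle\ff(Z),\cdot\rangle$. This gives:
\begin{equation}\label{eq dominate}
\text{every module $M$ lies on a component $Z'$ with $h_\infty(Z,Z')=h_\infty(Z,M)$.}
\end{equation}

\section{Two ways of rescaling}\label{sec scaling}

\subsection{Frobenius contraction}

\begin{lemma}\label{lem Frob}
Let $p$ be an odd prime and $\ba$ an integer vector such that $p\ba$ is a vertex of $P_\bi(C)$ for a component $C$. Then there is a component $C'$ with $\ba\in P_\bi(C')$ and $pP_{\bi'}(C')\subseteq P_{\bi'}(C)$ for every word $\bi'$.
\end{lemma}
\begin{proof}
The assignment $e_v^{(a)}\mapsto e_v^{(pa)}$ on divided powers extends to an algebra endomorphism of the hyperalgebra of $\sN$ over $\mathbb F_p$ (\cite[Theorem 35.1.8]{Lus93}, \cite[\S1]{KL02}). Apply its transpose to $\rho_C$. We get $f\in\mathbb F_p[\sN]$ whose coefficient of $z^\bb$, for any word, is the coefficient of $z^{p\bb}$ in $\rho_C$. So the Newton polytopes of $f$ lie in $\frac1pP_{\bi'}(C)$, and $\ba$ is a vertex of the one for $\bi$. Now apply Corollary \ref{cor indep}.
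\end{proof}

\subsection{Cabling}
For a module $M$, put
\[ M^{[n]}:=\BC[x,y]\otimes_{\BC[x^n,y^n]}M, \]
where $x^n,y^n$ act on $M$ as $x,y$, and $M_v$ is placed in degree $nv$. This is a module with $n\ell$ in place of $\ell$. For $z\in\Mat_n$, let $\se_v(z)\in\sN_{n\ell}$ be the corresponding block elementary matrix.

\begin{lemma}\label{lem cabling}\
\begin{enumerate}
\item[(a)] The socle and the head of $M^{[n]}$ are those of $M$, with $S_{nv}$ in place of $S_v$.
\item[(b)] Every monomial of $\delta_{M^{[n]}}(\se_{i_1}(z_1)\cdots\se_{i_m}(z_m))$ has its multidegree in $(z_1,\dots,z_m)$ in $nP_\bi(M)$.
\item[(c)] If $\ba$ is the type of $FM$, then the part of multidegree $n\ba$ is $\prod_k(\det z_k)^{a_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $M\mapsto M^{[n]}$ is exact and left adjoint to restriction to degrees in $n\Z$. It is also right adjoint to it, because the coefficient of $x^{n-1}y^{n-1}$ is a Frobenius form of degree zero. This proves (a).

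The matrix $\se_i(z)$ lies in the subgroup generated by the $\se_v$ with $|v-ni|<n$. By \eqref{eq delta}, the function in (b) is therefore the integral, with respect to Euler characteristic, of $\prod_k\delta_{D_k/D_{k-1}}(\se_{i_k}(z_k))$. Here $D_\bullet$ runs over the filtrations of $M^{[n]}$ with $D_k/D_{k-1}$ supported in $|v-ni_k|<n$. The $k$-th factor is homogeneous of degree $\dim(D_k/D_{k-1})_{ni_k}$. The restriction of $M^{[n]}$ to $n\Z$ is $M^{\oplus n}$, and $D_\bullet$ restricts to a flag in it whose type is this multidegree. As $P_\bi(M^{\oplus n})=nP_\bi(M)$, we get (b).

For (c), suppose inductively that $D_{k-1}=(F_{k-1}M)^{[n]}$. By right adjointness, $D_k/D_{k-1}$ is contained in $(F_kM/F_{k-1}M)^{[n]}$. This module is generated in degree $ni_k$, where both have dimension $na_k$. So they are equal. Finally, $S_i^{[n]}=\BC[x,y]/(x^n,y^n)$ is the projective module for the middle vertex of $A_{2n-1}$, and its function is the corner minor $\det z$.
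\end{proof}

\section{Lattices}\label{sec lattices}

\subsection{Paths}
Let $\CO=\BC[[t]]$ and $K=\BC((t))$. A \emph{path} of rank $r$ is a sequence of lattices $L_0,\dots,L_\ell$ in $K^r$ with $L_{v-1}\subseteq L_v\subseteq t^{-1}L_{v-1}$. Let $y$ act by inclusion and $x$ by multiplication by $t$. Among the paths with ends $L_0$ and $L_\ell$, the smallest and the largest are
\[ L^-_v=L_0+t^{\ell-v}L_\ell,\qquad L^+_v=t^{-v}L_0\cap L_\ell . \]
If $L_0=\CO$ and $L_\ell=t^{-k}\CO$ with $0<k<\ell$, then $L^+/L^-$ is the projective-injective module with head $S_k$. So $I=L^+/L^-$ is always injective, and every injective module arises in this way. The map $L\mapsto N=L/L^-$ identifies the paths with given ends with the submodules of $I$. The submodules of dimension $d$ form the quotient by $H$ of an open subset of a vector bundle over $\Lambda_d$, since $\hom(N,I)$ depends only on $d$.

The \emph{shape} of $L$ is the sequence of partitions $\mu_v$ with $L_v/L_0\cong\bigoplus_{j=1}^r\CO/t^{\mu_{v,j}}$. Its \emph{steps} $\nu_v=\mu_v-\mu_{v-1}$ lie in $\{0,1\}^r$. For $0\le a\le v$, the rank of $x^a$ on $N_v$ is
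\[ \sum_j\max(\mu_{v,j}-a,0)-\mathrm{length}(L^-_{v-a}/L_0). \]
So, for given ends, the shape of $L$ and the multi-segment $\m$ of $N$ determine each other. Hence the paths with given ends and shape form an irreducible variety. The closures of these varieties are the components of the variety of paths with those ends. Repeating each part of each $\mu_v$ exactly $n$ times replaces $I$ by $I^{\oplus n}$ and $\m$ by $n\m$.

If $L$ is a path, so is $(t^{-v}L_v^*)_v$. This duality is an isomorphism between varieties of paths, so it matches their components.

For tuples $U=(U_v)_{0\le v\le\ell}$ and $W=(W_v)_{0\le v\le\ell}$ of square matrices of sizes $r$ and $r'$, put
\[ \sM(U,W):=(U_0\otimes W_0\mid\dots\mid U_\ell\otimes W_\ell). \]
Let $\val\sM(U,W)$ be the least valuation of a maximal minor of this matrix.

\begin{lemma}\label{lem hom}
Let $L,L'$ be paths with modules $N\subseteq I$ and $M\subseteq I'$. Let the columns of $U_v$ be a basis of $L_v$, and those of $W_v$ a basis of $(L'_v)^*$. Then
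\[ \hom(N,M)=\val\sM(U,W)+\kappa . \]
The constant $\kappa$ depends only on $\dim N$ and on the ends of $L,L'$, and it is additive for direct sums in $L$.
\end{lemma}
\begin{proof}
Put $\mathcal H=\Hom(L_0,L'_0)\cap\Hom(L_\ell,L'_\ell)$. Its elements map $L^\pm$ to $L'^\pm$. We claim that $\mathcal H\to\Hom(I,I')$ is surjective. It suffices to check this in rank one. There $I$ is generated by $t^{-k}\in L_k^+$, and $\mathcal H\,t^{-k}=L'^+_k$. As $I'$ is injective, $\mathcal H\to\Hom(N,I')$ is surjective too.

The preimage of $\Hom(N,M)$ is $\mathcal H'=\bigcap_v\Hom(L_v,L'_v)$. Thus $\hom(N,M)=\hom(N,I')-\mathrm{length}(\mathcal H/\mathcal H')$. The dual lattice of $\mathcal H'$ is $\sum_vL_v\otimes(L'_v)^*$, which is the column span of $\sM(U,W)$.
\end{proof}

\subsection{Patterns}

\begin{defn}
A \emph{pattern} of rank $r$ is a finite sequence of steps $\nu_1,\nu_2,\ldots\in\Q^r$, with marked positions $0\le m_0<\dots<m_\ell$. Let $\CF_n(\nu)$ be the set of tuples
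\[ U_v=b_1t^{-\nu_1}\cdots b_{m_v}t^{-\nu_{m_v}}k_v\qquad(0\le v\le\ell). \]
Here all matrices are $r\times r$ arrays of $n\times n$ blocks, $t^{-\nu_j}$ is diagonal with scalar blocks, $k_v\in\GL_{nr}(\CO)$, and $b_j\in\GL_{nr}(\CO)$ is block lower triangular. For non-integral steps we replace $\CO$ by a suitable $\BC[[t^{1/e}]]$.
\end{defn}

The least valuation of a polynomial on $\CF_n(\nu)$ is attained when the $b_j$ and $k_v$ are generic constant matrices. In particular it is unaffected by extending $\CO$. Inserting zero steps does not change $\CF_n(\nu)$. A shape defines a pattern, with all positions marked. By duality, a component of a variety of paths $L'$ with $L'_0=\CO^{r'}$ defines a pattern for the lattices $(L'_v)^*$: subtract $(1,\dots,1)$ from each step of the dual shape.

\begin{lemma}\label{lem pattern}\
\begin{enumerate}
\item[(a)] Let $\nu$ come from a shape $\mu$. The paths spanned by the elements of $\CF_n(\nu)$ form a dense subset of the paths that start at $\CO^{nr}$ and have the $n$-fold repeated shape.
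\item[(b)] Replacing a step $e\nu_j$ by $e$ steps $\nu_j$ does not change $\CF_n(\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Block diagonal factors commute with the $t^{-\nu_j}$ and can be moved into the $k_v$. So we may assume $n=1$. Let $B$ be the lower triangular group. Since $\mu_v$ is decreasing, $t^{-\mu_v}B(\CO)t^{\mu_v}\subseteq B(\CO)$. Hence $L_v\in B(\CO)t^{-\mu_v}\CO^r$, and the shape is $\mu$.

Suppose that $L_{v-1}=t^{-\mu_{v-1}}\CO^r$. The choices of $L_v$ of type $\mu_v$ form one orbit, in a Grassmannian of $t^{-1}L_{v-1}/L_{v-1}$, of the block lower triangular group defined by $\mu_{v-1}$. In each block, $\nu_v$ selects the first basis vectors. So the $B$-orbit of this coordinate subspace is open in that orbit. Density follows by induction on $v$.

(b) Write a block lower triangular $b$ as $b'b''$, where $b'$ has only nonnegative weights and $b''$ only negative weights for the cocharacter $-\nu_j$. Both factors are block lower triangular and integral. In $t^{-\nu_j}bt^{-i\nu_j}$, move $b'$ to the left and $b''$ to the right. They remain integral.
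\end{proof}

The next lemma turns patterns into monomial valuations on a unipotent group. Pad the pattern with zero steps, so that it has $g$ steps, every marked position lies in $[1,g-1]$, and $\nu_{m_v}=0$. Put $D=r(g+1)$. Divide the columns of $\sN_{nD}$ into blocks $0,\dots,g$ of width $nr$. For $u\in\sN_{nD}$, let $U(u)_v$ be the part of the top $nr$ rows that lies in block $m_v$.

\begin{lemma}\label{lem network}
There is a word $\bi$ for $\sN_D$, depending only on $r$ and $g$, with the following property. For each pattern there is $\omega\in\Q^m$ such that, for every $n$, the least valuation of any polynomial on $\CF_n(\nu)$ equals its valuation at
\[ U\bigl(\se_{i_1}(t^{\omega_1}z_1)\cdots\se_{i_m}(t^{\omega_m}z_m)\bigr)\qquad\text{for generic }z_k\in\Mat_n(\BC). \]
If the pattern is integral, so is $\omega$.
\end{lemma}
\begin{proof}
Work with matrices whose entries lie in $\Mat_n$. The word $(2r-1,\dots,1)$ parametrizes the unipotent bidiagonal matrices of size $2r$. By column operations, a generic unipotent matrix with $i$ superdiagonals is the product of one with $i-1$ superdiagonals and a bidiagonal one. So the $r$-th power of this word maps dominantly to the unipotent matrices with $r$ superdiagonals. These are the matrices $\left(\begin{smallmatrix}c&b\\0&*\end{smallmatrix}\right)$ with $c$ upper unitriangular and $b$ lower triangular.

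Conjugation by $\mathrm{diag}(1,t^{\nu_j})$ multiplies the parameters by powers of $t$, and gives $\left(\begin{smallmatrix}c_j&b_jt^{-\nu_j}\\0&*\end{smallmatrix}\right)$. Place this matrix on the blocks $j-1$ and $j$, and multiply over $j=1,\dots,g$. For $j<g$, block $j$ of the top rows of the product is $b_1t^{-\nu_1}\cdots b_jt^{-\nu_j}c_{j+1}$. At a marked position, $\nu_j=0$ and $b_jc_{j+1}$ is a generic invertible matrix, independent of $b_jb_{j+1}$. So we obtain generic values of all the parameters of $\CF_n(\nu)$.
\end{proof}

We regard polynomials in $U$ as functions on $\sN_D$ through $u\mapsto U(u)$, with $n=1$. By the Borel--Weil theorem, the polynomials of degree $a$ in the maximal minors of the top $r$ rows are exactly the functions $f$ such that $f(\se_v(z)u)$ is constant in $z$ for $v\ne r$, and has degree at most $a$ for $v=r$. For $f=\delta_M$ this degree is $\hom(S_v,M)$, the maximum of the first coordinate on $P_{(v,\bj)}(M)$. Likewise $\delta_M(u\se_v(z))$ has degree $\hom(M,S_v)$. The degrees of $\delta_M$ in the individual columns are the coordinates of $a\varpi_r-\dim M$, where $\varpi_r$ is the $r$-th fundamental weight of $\GL_D$. So Corollary \ref{cor indep} gives:

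\begin{lemma}\label{lem spaces}
The $\SL_r$-invariant polynomials in $U$ of degree $ar$ have as a basis the $\rho_C$ such that a generic module in $C$ has socle contained in $S_r^a$, and $a\varpi_r-\dim C$ vanishes on the unmarked columns. Those that are invariant under $U_v\mapsto U_vc_v$, for all upper unitriangular $c_v$, have as a basis the $\rho_C$ for which, in addition, the head is supported at multiples of $r$.
\end{lemma}

Here $\dim C$ stands for the dimension vector of the modules in $C$.

\section{Saturation}\label{sec sat}

\subsection{The ring of determinants}
Fix a component $Z$. Embed a generic module of $Z$ in an injective module, and let $\nu$ be the pattern of the resulting shape, of rank $r$. Fix $r'$. Let $\CV_n$ be the space of $\SL_{r'}$-invariant polynomials of degree $nrr'$ in $W=(W_0,\dots,W_\ell)$. Let
\[ R_n\subseteq\CV_n\otimes K \]
be the $\CO$-span of the maximal minors of $\sM(U,\cdot)$, for $U\in\CF_n(\nu)$.

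A \emph{point} is a tuple $W$ of invertible matrices over some $\BC((t^{1/e}))$. Write $\val R_n(W)$ for the least valuation at $W$ of an element of $R_n$. If $W$ comes from a path with module $M$, then Lemmas \ref{lem hom} and \ref{lem pattern}(a) give
\begin{equation}\label{eq Rn}
\val R_n(W)=\hom(nZ,M)-n\kappa .
\end{equation}

\begin{lemma}\label{lem stable}
The sum $R=\bigoplus_{n\ge0}R_n$ is a finitely generated $\CO$-algebra. There are an integer $n_0$ and a function $\phi$ on points such that $\val R_n(W)\geq n\phi(W)$ for all $n$, with equality for $n\geq n_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem network} and the Cauchy--Binet formula, $R_n$ is spanned by the determinants $\det(\sM(U,W)T)$. Here $U$ is a fixed noncommutative polynomial in the $z_k\in\Mat_n(\BC)$, and $T$ is an array of further elements of $\Mat_n(\BC)$. Linearize, by repeated use of $\det(A+BC)=\det\left(\begin{smallmatrix}A&B\\-C&1\end{smallmatrix}\right)$. The determinants become
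\[ \det\Bigl(A_0\otimes1+\sum_jA_j\otimes z_j\Bigr), \]
where the $A_j$ are matrices over $\BC[t^{\pm1}][W]$, of some size $s$, that do not depend on $n$.

Let $\mathsf R$ be the ring of $\SL_s\times\SL_s$-invariants of tuples of $s\times s$ matrices. Its part $\mathsf R_n$ of degree $ns$ is spanned by the functions $\det(\sum_{j\ge0}A_j\otimes z_j)$ (\cite[Theorem 1]{DW00}). By density we may take $z_0$ invertible, and then $z_0=1$. So $R$ is a quotient of $\CO\otimes\mathsf R$, and is finitely generated. For $n\geq s$, the common zero set of $\mathsf R_n$ is the null cone (\cite[Theorem 1.8]{DM17}). By Hilbert's theorem, $\mathsf R$ is then integral over the subalgebra generated by $\mathsf R_n$. Hence $\frac1{n'}\val R_{n'}(W)\geq\frac1n\val R_n(W)$ for all $n'$.
\end{proof}

A pattern $\nu'$ of rank $r'$ defines a valuation $\sigma_{\nu'}$ on $K[W]$, by taking the least valuation on $\CF_1(\nu')$. We call such valuations \emph{standard}. Put $\phi(\sigma)=\sigma(R_n)/n$ for $n\geq n_0$. Our goal is to prove that $\sigma(R_1)=\phi(\sigma)$ for every standard $\sigma$.

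\subsection{The linear system is complete}
Let $\lambda=(\lambda_v)$ be a tuple of Young diagrams in $[1,r]\times[1,r']$, of total size $rr'$. Denote the columns of $U_v$ and $W_v$ by $u_{v,a}$ and $w_{v,b}$, and put
\[ \Phi_\lambda(U,W):=\det\bigl(u_{v,a}\otimes w_{v,b}\bigr)_{v,\ (a,b)\in\lambda_v}. \]
Let $\CU_\lambda$ be the space of $\SL_r$-invariant polynomials in $U$ that are highest weight vectors of weight $(\lambda_v)$ for the right action of $\GL_r^{\ell+1}$. Define $\CV_\lambda\subseteq\CV_1$ in the same way, using the transposed diagrams. Apply \cite[Theorem 1]{DW00} to the star-shaped quiver whose arms are complete flags. It says that $\CU_\lambda$ is spanned by the $\Phi_\lambda(\cdot,W)$, and $\CV_\lambda$ by the $\Phi_\lambda(U,\cdot)$. In other words,
\begin{equation}\label{eq perfect}
\Phi_\lambda\in\CU_\lambda\otimes\CV_\lambda\quad\text{is a non-degenerate tensor.}
\end{equation}
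By the skew Cauchy formula, the translates of the $\Phi_\lambda$ span the maximal minors of $\sM$. So the highest weight vectors in $R_1$ that lie in $\CV_\lambda\otimes K$ are spanned by the $\Phi_\lambda(U,\cdot)$ with $U\in\CF_1(\nu)$. As $\CF_1(\nu)$ is Zariski dense, $R_1$ is a lattice in $\CV_1\otimes K$.

All of this applies with $nr$ in place of $r$. Let $\lambda^{[n]}$ be obtained from $\lambda$ by repeating each row $n$ times. Form direct sums by interleaving coordinates. Then, with a suitable order of the columns,
\begin{equation}\label{eq product}
\Phi_{\lambda^{[n]}}(U^1\oplus\dots\oplus U^n,W)=\prod_j\Phi_\lambda(U^j,W).
\end{equation}
Restriction to such direct sums is a linear map $\res:\CU_{\lambda^{[n]}}\to\CU_\lambda^{\otimes n}$.

\begin{lemma}\label{lem reduced}
If $f\in R_1\setminus tR_1$ is a highest weight vector, then $f^n\notin tR_n$ for all $n$.
\end{lemma}
\begin{proof}
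Say $f\in\CV_\lambda\otimes K$. Let $\bi,\omega$ be attached to $\nu$ by Lemma \ref{lem network}. By Lemma \ref{lem spaces}, $\CU_\lambda$ has a basis of elements $\rho_C$. By \eqref{eq perfect}, we have $\Phi_\lambda=\sum_C\rho_C\otimes\psi_C$ for a basis $\psi_C$ of $\CV_\lambda$. Let $w(C)$ be the minimum of $\omega$ on $P_\bi(C)$.

The polynomials $t^{-w(C)}\rho_C(\prod_k\se_{i_k}(t^{\omega_k}z_k))$ have coefficients in $\CO$. They are linearly independent modulo $t$, by Proposition \ref{prop Mukai} for a generic perturbation of $-\omega$. Hence the $t^{w(C)}\psi_C$ form an $\CO$-basis of $R_1\cap(\CV_\lambda\otimes K)$. Write $f=\sum a_Ct^{w(C)}\psi_C$, and define a linear form $\xi$ on $\CU_\lambda$ by $\xi(\rho_C)=a_Ct^{w(C)}$. Some $a_C$ is a unit. Among these $C$, fix the one for which $\ff(C)$ is lexicographically smallest.

Let $M$ be generic in $C$, and put $G=\delta_{M^{[n]}}$. The dimension vector of $M^{[n]}$ is the linear interpolation of $n\dim M$. Together with Lemma \ref{lem cabling}(a), this shows that $G\in\CU_{\lambda^{[n]}}$. By Lemma \ref{lem cabling}(b), $\val G\geq nw(C)$ on $\CF_n(\nu)$.

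Suppose that $f^n\in tR_n$. By \eqref{eq product}, $f^n$ is the contraction of $\Phi_{\lambda^{[n]}}$ with $\xi^{\otimes n}\circ\res$. By \eqref{eq perfect} for $\lambda^{[n]}$, this form is then a $t\CO$-linear combination of evaluations at elements of $\CF_n(\nu)$. Therefore
\begin{equation}\label{eq contra}
\val\xi^{\otimes n}(\res G)>nw(C).
\end{equation}

Now expand $\res G$ in the basis $\rho_{C_1}\otimes\dots\otimes\rho_{C_n}$. Apply Lemma \ref{lem cabling}(b) with diagonal matrices $z_k$, and Corollary \ref{cor indep}, to the words $\bi$ and $\bj$. Every term that occurs satisfies
\[ \sum_jw(C_j)\geq nw(C),\qquad\sum_j\ff(C_j)\leq_{\rm lex}n\ff(C). \]
So the only possible term with $\ff(C_j)\geq_{\rm lex}\ff(C)$ for all $j$ is $\rho_C^{\otimes n}$. This term does occur, since by Lemma \ref{lem cabling}(c) the function $\res G$ contains the monomial with exponent $\ff(C)$ in each factor. It contributes valuation exactly $nw(C)$ to $\xi^{\otimes n}(\res G)$. Every other term has some $\ff(C_j)<_{\rm lex}\ff(C)$. Then $a_{C_j}$ is not a unit, and the term contributes a larger valuation. This contradicts \eqref{eq contra}.
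\end{proof}

\begin{prop}\label{prop complete}
If $f\in\CV_1\otimes K$ satisfies $\val f(W)\geq\phi(W)$ at every point $W$, then $f\in R_1$.
\end{prop}
\begin{proof}
These $f$ form an $\CO$-module that contains $R_1$ and is stable under $\GL_{r'}^{\ell+1}$. If it is larger than $R_1$, it contains $t^{-1}f_0$ for a highest weight vector $f_0\in R_1\setminus tR_1$. We may take $f_0$, and generators of $R$, in $\BC[t^{\pm1}][W]$.

By Lemma \ref{lem reduced}, $f_0$ is not nilpotent in $R/tR$. So it does not vanish identically on some component of the fibre $t=0$ of the variety defined by these generators. This gives a divisorial valuation of $\BC(t,W)$ that is nonnegative on the generators, positive on $t$, and zero on $f_0$. A general arc transversal to the divisor is a point $W$ with $\phi(W)\geq0$ and $\val f_0(W)=0$. Then $t^{-1}f_0$ violates the hypothesis.
\end{proof}

\subsection{Standard valuations suffice}

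\begin{prop}\label{prop standard}
If $f\in\CV_1\otimes K$ satisfies $\sigma(f)\geq\phi(\sigma)$ for every standard valuation $\sigma$, then $f\in R_1$.
\end{prop}
\begin{proof}
Let $W$ be a point over $\BC((s))$, where $s^e=t$. We work over $\BC[[s]]$, where the pattern $\nu$ becomes $e\nu$. Let $L'_v$ be the dual of the lattice spanned by $W_v$. The difference $\val f-\phi$ is invariant under the left action of $\GL_{r'}$, so we may assume that $L'_0$ is the standard lattice.

The sequence $(L'_v)$ need not be a path. Choose integers $0=c_0\ll c_1\ll\dots\ll c_\ell$. For lattices $(L_v)$ from $\CF_n(\nu)$, we build two longer paths $\widetilde L,\widetilde L'$. They pass from the pair $s^{-c_{v-1}}(L_{v-1},L'_{v-1})$ to the pair $s^{-c_v}(L_v,L'_v)$ in two phases.
\begin{itemize}
\item First $\widetilde L'$ grows along any path, while $\widetilde L$ is constant.
\item Then $\widetilde L$ takes $e$ steps $\nu_v$ and $c_v-c_{v-1}$ steps $(1,\dots,1)$, while $\widetilde L'$ is constant.
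\end{itemize}
The lattice $\Hom(\widetilde L_i,\widetilde L'_i)$ grows in the first phase and shrinks in the second. So the new positions do not affect the intersection of these lattices.

The partial sums of the steps of $\widetilde L$ are partitions. So the steps come from a shape, and hence from a component $\widetilde Z$. Use Lemma \ref{lem pattern}, then \eqref{eq Rn} for the longer paths, and then Proposition \ref{prop asym}. We get
\begin{equation}\label{eq long}
e\,\phi(W)=h_\infty(\widetilde Z,\widetilde M)-\widetilde\kappa,
\end{equation}
where $\widetilde M$ is the module of $\widetilde L'$. The same formula holds, with the same constant, for every path with the same ends and dimension vector as $\widetilde L'$. Indeed, such a path is again constant in the second phases.

By \eqref{eq dominate}, $\widetilde L'$ lies on a component of the variety of these paths on which the generic value of $h_\infty(\widetilde Z,\cdot)$ equals its value at $\widetilde M$. Take the pattern of the dual lattices of this component. Keep only the original $\ell+1$ marks, and absorb the scalars $s^{c_v}$ into the steps. Let $\sigma$ be the resulting standard valuation. By Lemma \ref{lem pattern}(a) and semicontinuity, $\val f(W)\geq\sigma(f)$. By \eqref{eq long}, $\phi(\sigma)=\phi(W)$. So $\val f(W)\ge\phi(W)$, and Proposition \ref{prop complete} applies.
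\end{proof}

\subsection{Proof of Theorem \ref{thm sat}}
Say that a pattern has \emph{length} $h$ if it has $(\ell+1)h+1$ steps, its marks are $h,2h,\dots,(\ell+1)h$, and its marked steps are zero. Any pattern can be padded to any sufficiently large length. Let $R^{(h)}$ be the set of $f\in\CV_1\otimes K$ with $\sigma(f)\geq\phi(\sigma)$ for all standard $\sigma$ of length $h$. These are lattices containing $R_1$, and they decrease with $h$. By Proposition \ref{prop standard}, $R^{(h)}=R_1$ for large $h$.

\begin{prop}\label{prop vertex}
We have $\sigma(R_1)=\phi(\sigma)$ for every standard valuation $\sigma$.
\end{prop}
\begin{proof}
Choose $h$ such that $\sigma$ has length $h$ and $R^{(h)}=R_1$. Let $\bi$ be the word of Lemma \ref{lem network} for rank $r'$ and length $h$. Pull elements of $K[W]$ back to the coordinates $z_k$. For $\omega\in\Q^m$, let $\sigma_\omega$ be the monomial valuation with $\sigma_\omega(t^jz^\bb)=j+\omega\cdot\bb$. Every standard valuation of length $h$ has this form. Say $\sigma=\sigma_{\omega_0}$.

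By Lemma \ref{lem stable}, there is a concave piecewise affine function $\phi(\omega)$ with $\sigma_\omega(R_n)=n\phi(\omega)$ for all $n\geq n_0$. Since $\phi(\omega)=\sigma_\omega(R_{n_0+1})-\sigma_\omega(R_{n_0})$, its affine pieces have integer coefficients. Choose a piece $\gamma+\omega\cdot\ba$ that agrees with $\phi$ at $\omega_0$ and on a non-empty open set. Then $\ba$ is a vertex of the polyhedron
\[ \mathcal P=\{\bb\mid\gamma+\omega\cdot\bb\geq\phi(\omega)\text{ for all }\omega\}. \]

Let $p\geq n_0$ be an odd prime. Some element of $R_p$ contains the monomial $t^{p\gamma}z^{p\ba}$. Its coefficient of $t^{p\gamma}$ is an element of $\CV_p$ whose Newton polytope lies in $p\mathcal P$ and contains $p\ba$. By Corollary \ref{cor indep} and Lemma \ref{lem spaces}, there is $\rho_C\in\CV_p$ with $p\ba\in P_\bi(C)\subseteq p\mathcal P$. Lemma \ref{lem Frob} now gives a component $C'$ with $\ba\in P_\bi(C')\subseteq\mathcal P$. Its dimension vector is $\frac1p$ times that of $C$, and its socle multiplicities are at most $\frac1p$ times those of $C$. So $\rho_{C'}\in\CV_1$, by Lemma \ref{lem spaces}.

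The element $f=t^\gamma\rho_{C'}$ satisfies $\sigma_\omega(f)\geq\phi(\omega)$ for all $\omega$, with equality at $\omega_0$. Thus $f\in R^{(h)}=R_1$ and $\sigma(R_1)\leq\phi(\sigma)$. The opposite inequality is part of Lemma \ref{lem stable}.
\end{proof}

Let $Z'$ be any component. Realize it by paths of some rank $r'$, and let $\sigma$ be the standard valuation given by their dual lattices. By \eqref{eq Rn} and Proposition \ref{prop asym}, we have $\sigma(R_1)=\hom(Z,Z')-\kappa$ and $\phi(\sigma)=h_\infty(Z,Z')-\kappa$. So Proposition \ref{prop vertex} gives
\begin{equation}\label{eq Schofield}
\hom(Z,Z')=\max\{\langle\ff(Z),\bc\rangle\mid\bc\in P_{\bj\bj}(Z')\}.
\end{equation}
As $\ff(nZ)=n\ff(Z)$, it follows that $\hom(nZ,Z')=n\hom(Z,Z')$. Linear duality, followed by $v\mapsto\ell-v$, reverses homomorphisms and reflects multi-segments. This gives the same statement in the second variable. The statement for $\ext^1$ follows from \eqref{eq CB}. \qed

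\section{Poles of intertwining operators}\label{sec poles}

\subsection{Quiver Hecke algebras}
We work with graded modules over the quiver Hecke algebras of type $A$ over $\BC$. Their generators are the idempotents $e(\cdot)$ attached to words, the dots $\mathsf x_k$ of degree $2$, and the crossings $\tau_k$. A crossing of the colours $v,v'$ has degree $-(\alpha_v,\alpha_{v'})$. We use the following facts.

\begin{enumerate}
\item[(F1)] The self-dual simple modules $\sL_Z$ form the basis dual to the intersection cohomology complexes $\IC_Z$ of the orbits of $x$. A graded module whose composition factors are all self-dual, up to one common shift, is semisimple. Both statements follow from the realization of the algebra as an $\Ext$-algebra in \cite{VV11}.
\item[(F2)] Under this duality, convolution is dual to Lusztig's restriction functor. The weight space $e(i_1^{a_1}\cdots i_m^{a_m})\sL_Z$ is nonzero exactly when a shift of $\IC_Z$ is a summand of Lusztig's complex for $x$-stable flags of type $\ba$. Every point of the singular support of that complex is a module with a flag of type $\ba$ (\cite{VV11}, \cite[\S13]{Lus91}).
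\item[(F3)] Let $\sL,\sL'$ be simple, and let $\sL_z$ be obtained by adding a variable $z$ of degree $2$ to all dots. The renormalized $R$-matrix $\sL_z\circ\sL'\to\sL'\circ\sL_z$ is homogeneous, of degree denoted $\Lambda(\sL,\sL')$. Its value $\mathbf r$ at $z=0$ is nonzero. Its composite with the renormalized $R$-matrix in the other direction is a nonzero multiple of $z^{\mathfrak d}$, where $2\mathfrak d=\Lambda(\sL,\sL')+\Lambda(\sL',\sL)$ (\cite[\S\S2.2, 3.2]{KKKO18}).
\end{enumerate}

Call $\ba$ an \emph{exponent} of $\sL_Z$ if the weight space in (F2) is nonzero. These are the exponents of the monomials in the character of $\sL_Z$, viewed as a function on $\sN$.

\begin{lemma}\label{lem exponents}
For every word $\bi$, each exponent of $\sL_Z$ is the type of a flag in a generic module of $Z$, and each vertex of $P_\bi(Z)$ is an exponent.
\end{lemma}
\begin{proof}
The first assertion follows from (F2), since $Z$ lies in the singular support of $\IC_Z$. An $x$-stable $\bj$-flag of type $\ff(Z)$ consists of subspaces of the kernels of powers of $x$. So the variety of such flags maps to the closure of the orbit, bijectively over the orbit itself. Hence $\ff(Z)$ is an exponent, and it is the lexicographically largest one. It follows that $\rho_Z$ occurs in the character of $\sL_Z$. By Corollary \ref{cor indep}, the Newton polytope of the character is then $P_\bi(Z)$.
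\end{proof}

For the rest of the section, let $\sL=\sL_Z$ and $\sL'=\sL_{Z'}$, with dimension vectors $d$ and $d'$.

\subsection{The lower bound}

\begin{lemma}\label{lem lower}
Let $\bi$ be $\bj$ or $\bj\bj$, let $\ba=\ff(Z)$, and let $\bc$ be an exponent of $\sL'$. Then
\[ \Lambda(\sL,\sL')\geq2\langle\ba,\bc\rangle-(d,d'). \]
If equality holds, then $\ba+\bc$ is an exponent of a constituent of the image of $\mathbf r$.
\end{lemma}
\begin{proof}
Consider the weight spaces of $\sL_z\circ\sL'$ and $\sL'\circ\sL_z$ for the word $i_1^{a_1+c_1}\cdots i_m^{a_m+c_m}$. Each is a direct sum over shuffles, indexed by the set $J$ of positions of the letters coming from $\sL$. The dots are triangular for the Bruhat order on shuffles. In the first module they can only move $J$ to the left, and in the second only to the right. On the graded piece of $J$, the eigenvalue of $\mathsf x_k$ is $z$ if $k\in J$, and $0$ otherwise.

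Let $\bb(J)$ count the elements of $J$ in each block. If the summand of $J$ is nonzero, then $\bb(J)$ is an exponent of $\sL$. By Lemma \ref{lem exponents}, its partial sums are then at most those of $\ba$. So the summands with $\bb(J)=\ba$ form a submodule $A$ of the first weight space for the dots, and a quotient $A'$ of the second. Over $\BC(z)$, both are sums of generalized eigenspaces for the same eigenvalues, and the $R$-matrix is invertible. Hence the induced map $A\to A'$ is injective.

The crossings inside the blocks contribute the same graded factor to $A$ and to $A'$. The other crossings contribute the degrees
\[ -\sum_{k>l}(\alpha_{i_k},\alpha_{i_l})a_kc_l\ \text{ to }A,\qquad-\sum_{k<l}(\alpha_{i_k},\alpha_{i_l})a_kc_l\ \text{ to }A'. \]
So, as a graded free $\BC[z]$-module, $A'$ is $A$ shifted up by $\lambda=\langle\ba,\bc\rangle-\langle\bc,\ba\rangle=2\langle\ba,\bc\rangle-(d,d')$. The determinant of $A\to A'$ is a nonzero homogeneous element of $\BC[z]$, of degree $(\Lambda(\sL,\sL')-\lambda)\operatorname{rank}A$. This proves the inequality. In the case of equality, the map is invertible at $z=0$.
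\end{proof}

By Lemma \ref{lem exponents}, we may take for $\bc$ a vertex at which the maximum in \eqref{eq Schofield} is attained. Therefore
\begin{equation}\label{eq lower}
\Lambda(\sL,\sL')\geq2\hom(Z,Z')-(d,d').
\end{equation}

\subsection{The upper bound}
Write $[\sL\circ\sL']=q^{-(d,d')/2}\sum_{Z''}c_{Z''}(q)[\sL_{Z''}]$. By duality, $[\sL'\circ\sL]$ is given by the same formula with $c_{Z''}(q^{-1})$. Let $j_-$ and $j_+$ be the smallest and the largest exponents of $q$ that occur in the $c_{Z''}$.

\begin{lemma}\label{lem upper}
We have $j_+-j_-\leq\ext^1(Z,Z')$.
\end{lemma}
\begin{proof}
Take generic $N\in Z$ and $M\in Z'$, and let $(x,y)$ be the module $N\oplus M$. Let $V$ be the space of operators of degree $-1$ on it, and let $\h=\mathrm{Lie}(H)$. Scaling $M$ grades $V$ and $\h$ by the weights $-,0,+$. Up to a fixed shift, Lusztig's restriction is the hyperbolic localization $\mathsf h=i_0^*i_+^!$ for
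\[ V_0\xrightarrow{i_0}V_0\oplus V_+\xrightarrow{i_+}V, \]
with a suitable choice of sign (\cite{Bra03}). So the exponents of $c_{Z''}$ record the shifts with which $\IC_Z\boxtimes\IC_{Z'}$ occurs in $\mathsf h(\IC_{Z''})$.

View $y$ as a linear function on $V$, of weight zero. The perverse vanishing cycle functor $\varphi_y$ is $t$-exact and commutes with $\mathsf h$ (\cite[Theorem 3.3]{Ric19}). Near $x$, the complex $\IC_Z\boxtimes\IC_{Z'}$ is the constant sheaf on an orbit, and $y$ has a critical point at $x$ on this orbit. So its vanishing cycles are nonzero near $x$. It therefore suffices to bound the perverse amplitude of $\mathsf h(\mathcal G)$ near $x$, uniformly for $\mathcal G=\varphi_y(\IC_{Z''})$.

The perverse sheaf $\mathcal G$ is equivariant for the centralizer $H^y$, and is supported on the subspace $V^y$ of operators that commute with $y$. Put $n_\pm=\dim V^y_\pm$ and $m_\pm=\dim[\h^y_\pm,x]$. Inside $V^y$, the embedding $i_+$ has codimension $n_-$. It factors through a subspace of codimension $m_-$ that is transversal to the orbits near $x$. So near $x$ it has amplitude in $[m_-,n_-]$. In the same way, using the group $\exp\h^y_+$, the functor $i_0^*$ has amplitude in $[-n_+,-m_+]$. Hence $j_+-j_-\leq n_++n_--m_+-m_-$.

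The transpose of $[\cdot,y]:V_\pm\to\h_\pm$ has kernel $\h^y_\mp$. So $n_\pm=\dim V_\pm-\dim\h_\mp+\dim\h^y_\mp$. Also
\[ m_++m_-=\dim\h^y_++\dim\h^y_--\hom(N,M)-\hom(M,N). \]
The bound thus equals $\hom(N,M)+\hom(M,N)-(d,d')$, which is $\ext^1(N,M)$ by \eqref{eq CB}.
\end{proof}

\begin{thm}\label{thm KLR}
For all components $Z,Z'$, we have
\[ \Lambda(\sL_Z,\sL_{Z'})=2\hom(Z,Z')-(d,d'),\qquad\mathfrak d=\ext^1(Z,Z'). \]
The image of $\mathbf r$ is semisimple.
\end{thm}
\begin{proof}
Put $\Lambda=\Lambda(\sL,\sL')$ and $\Lambda'=\Lambda(\sL',\sL)$. Suppose that a constituent $\sL_{Z''}$ of $\sL\circ\sL'$, with exponent $j$, survives in the image of $\mathbf r$. Then $c_{Z''}$ contains both $q^j$ and $q^{-j-\Lambda}$. Hence $j_-\leq-\Lambda/2$, and similarly $j_+\geq\Lambda'/2$. By \eqref{eq CB}, \eqref{eq lower} and Lemma \ref{lem upper},
\[ \ext^1(Z,Z')\leq\tfrac12(\Lambda+\Lambda')\leq j_+-j_-\leq\ext^1(Z,Z'). \]
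So \eqref{eq lower} is an equality, and $j_-=-\Lambda/2$. Since $j$ and $-j-\Lambda$ are both at least $j_-$, every constituent of the image has $j=-\Lambda/2$. The image is semisimple by (F1).
\end{proof}

\subsection{Proof of Theorem \ref{thm main} and Corollary \ref{cor main}}
By \cite{BK99} and \cite{BK09,Rou08}, the representations of finite length supported on the line of $\rho$ are equivalent to the finite-dimensional ungraded modules over the quiver Hecke algebras on which the dots are nilpotent. Jacquet functors correspond to restriction. Thus $\pi_\m$ corresponds to $\sL=\sL_{Z_\m}$, $\pi_\n$ corresponds to $\sL'=\sL_{Z_\n}$, and $\pi_\m\times\pi_\n$ corresponds to the coinduced module $\sL'\circ\sL$. Take the dots to be logarithms of the normalized Bernstein generators. Then twisting by $\lvert\cdot\rvert^s$ adds to the dots a nonzero multiple $z$ of $s$.

The operator $J(s)$ is the restriction of a product of rank one operators. Up to invertible power series in $\mathsf x_k-\mathsf x_{k+1}$, these are the intertwiners that define the $R$-matrix, divided by $\mathsf x_k-\mathsf x_{k+1}$ when the two colours agree. This division accounts for the simple pole on $\rho\times\rho$. The product of the invertible factors is symmetric in the dots of each colour in each module, so it acts by a unit of $\BC[[z]]$. What remains is a multiple of the $R$-matrix by a power of $z$, and it is homogeneous of degree $-(d,d')$. Hence $J(s)$ has a pole of order $\frac12(\Lambda(\sL',\sL)+(d,d'))$, with leading coefficient a multiple of $\mathbf r:\sL'\circ\sL\to\sL\circ\sL'$. By (F3), this coefficient is invertible exactly when $\mathfrak d=0$. Theorem \ref{thm main} now follows from Theorem \ref{thm KLR}.

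If $\pi_\m\times\pi_\n$ is irreducible, so is $\pi_\n\times\pi_\m$, and the nonzero leading coefficient is invertible. If the leading coefficient is invertible, then $\pi_\m\times\pi_\n$ is isomorphic to its semisimple image. This proves parts (a) and (b) of the corollary.

For (c), use the word $\bj$, and put $\ba=\ff(Z_\m)$ and $\bc=\ff(Z_\n)$. By semicontinuity, every extension $E$ of $M$ by $N$ has multi-segment $\m+\n$. So $FE$ is an extension of $FM$ by $FN$, and $H^1(FM,FN)\to\Ext^1(M,N)$ is surjective. On the other hand, Lemma \ref{lem H2} gives
\[ h^1(FM,FN)=\hom(M,N)-\langle\bc,\ba\rangle,\qquad h^1(FN,FM)=\hom(N,M)-\langle\ba,\bc\rangle . \]
By \eqref{eq CB} these two numbers add up to $\ext^1(M,N)$. So the second is zero, and $\hom(Z_\m,Z_\n)=\langle\ba,\bc\rangle$.

By Theorem \ref{thm KLR}, equality holds in Lemma \ref{lem lower}. Thus the image of $\mathbf r:\sL\circ\sL'\to\sL'\circ\sL$ has a constituent with exponent $\ba+\bc=\ff(Z_{\m+\n})$. This is the lexicographically largest exponent in $\sL\circ\sL'$, so the constituent is $\sL_{Z_{\m+\n}}$. The image is semisimple, so $\sL_{Z_{\m+\n}}$ embeds in $\sL'\circ\sL$. That is, $\pi_{\m+\n}\hookrightarrow\pi_\m\times\pi_\n$. \qed

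\end{document}
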